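\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\la}{\longrightarrow}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fD}{f\mathcal D}
\newcommand{\tC}{\widetilde C}
\newcommand{\Hom}{\operatorname{Hom}}
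\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\CoEnd}{\operatorname{CoEnd}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\vi}{{\sf (i)} }
\newcommand{\vii}{{\sf (ii)} }
\newcommand{\viii}{{\sf (iii)} }
\newcommand{\viv}{{\sf (iv)} }

\begin{document}

\title{Framed $E_2$-coalgebra of string topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular chains of the free loop space of an oriented manifold, taken relative to the constant loops and shifted in degree, form a homotopy coalgebra over the framed little disks operad. The coproduct is that of Sullivan and Goresky-Hingston, and the circle acts by rotating loops. The result holds over the integers, and the manifold need not be simply connected, compact or smooth. This lifts to the chain level the Batalin-Vilkovisky coalgebra which Chen and Gan found on rational homology in the closed simply connected case.
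\end{abstract}

\maketitle

\centerline{\sf Table of Contents}
\begin{center}\footnotesize
\begin{tabular}{rl}
1.&{\tt Introduction.}\\
2.&{\tt Cacti and their cellular chains.}\\
3.&{\tt The Thom classes.}\\
4.&{\tt The operad of local operations.}\\
5.&{\tt The framed $E_2$-coalgebra.}\\
6.&{\tt The Batalin-Vilkovisky coalgebra and the gravity coalgebra.}
\end{tabular}
\end{center}

\section{\bf Introduction}

Let $LM$ be the free loop space of an oriented $m$-manifold $M$. Chen and Gan \cite{CG} proved that the reduced Hochschild homology of a DG open Frobenius algebra is a Batalin-Vilkovisky coalgebra. For $M$ closed and simply connected, they applied this to a Poincar\'e duality model and obtained a Batalin-Vilkovisky coalgebra structure on $H_*(LM,M;\Q)$. The Batalin-Vilkovisky operad is the homology of the framed little disks operad \cite{Ge}, so one expects this structure to come from a coaction of framed little disks on the chains of $(LM,M)$. We construct such a coaction, over the integers and for every oriented manifold.

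\subsection{}
We fix a principal ideal domain $k$, for instance $\Z$ or a field. We fix a second countable Hausdorff topological manifold $M$ without boundary, of dimension $m\ge1$. It is assumed oriented unless $k$ has characteristic $2$. The space $LM$ consists of the continuous maps from $S^1=\R/\Z$ to $M$, and $M\subset LM$ is the subspace of constant loops. We write
$$\tC:=C_*(LM,M;k)$$
for the relative singular chains.

Complexes are graded homologically, except that $H^j$ and $\Ext^j$ carry their usual degrees. As in \cite{CG}, we put $V[a]_j=V_{j+a}$. Operads have arities $n\ge1$. We denote by $\fD$ the framed little $2$-disks operad, and by $\CoEnd(V)$ the DG operad with components $\Hom(V,V^{\ot n})$.

\begin{definition}[Framed $E_2$-coalgebra]
A \emph{framed $E_2$-coalgebra} structure on a complex $V$ of free $k$-modules is a morphism $C_*(\fD;k)\to\CoEnd(V)$ in the homotopy category of DG operads. Such a morphism is given by a zigzag of operad maps in which the backward arrows are quasi-isomorphisms. Framed $E_2$-algebras are defined in the same way using $\End(V)$.
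\end{definition}

\subsection{}
Rotation of loops gives an operator $B$ of degree $1$ on $\tC$. To recall the coproduct, put
$$\cF=\{(s,\gamma)\in[0,1]\times LM:\gamma(0)=\gamma(s)\},\qquad
\cF_0=(\{0,1\}\times LM)\cup([0,1]\times M).$$
Cutting $\gamma$ at time $s$ is a map $\cut:(\cF,\cF_0)\to(LM,M)^2$. Let $\tau$ be the pullback of the Thom class of the diagonal of $M$ by $(s,\gamma)\mapsto(\gamma(0),\gamma(s))$. In sheaf cohomology we have the composite
\begin{equation}\label{GH}
H^*\big((LM,M)^2\big)\xrightarrow{\cut^*}H^*(\cF,\cF_0)\xrightarrow{\ \tau\ }H^{*+m}([0,1]\times LM,\cF_0)\cong H^{*+m-1}(LM,M),
\end{equation}
where the second arrow extends a class to a neighborhood of $\cF$ and multiplies it by $\tau$. This makes sense with coefficients in any bounded complex of free $k$-modules, and is natural in the coefficients. It is therefore dual to a chain map
$$\vee:\tC\la\tC\ot\tC$$
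of degree $1-m$, unique up to homotopy. For closed smooth $M$ this is the coproduct of Sullivan \cite{Su04} and Goresky-Hingston \cite{GH}, in the form given by Hingston and Wahl \cite[Theorem A]{HW}. They perform the extension by an explicit retraction, and they insert a sign which here is part of the degree shift.

We can now state the main theorem.

\begin{theorem}\label{main}
The complex $C_*(LM,M;k)[1-m]$ has the structure of a framed $E_2$-coalgebra. The generators of $H_0(\fD(2))$ and $H_1(\fD(1))$ act, up to sign and chain homotopy, by $\vee$ and $B$.
\end{theorem}

\begin{corollary}\label{corBV}
The cochain complex $C^*(LM,M;k)$, with degrees raised by $m-1$, is a framed $E_2$-algebra whose product induces the Goresky-Hingston product. If $k$ is a field, then $H_*(LM,M;k)[1-m]$ is a Batalin-Vilkovisky coalgebra with differential $B$ and coproduct $\vee$.
\end{corollary}

\begin{corollary}\label{corgrav}
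If $k$ is a field of characteristic zero, then $H_*^{S^1}(LM,M;k)[2-m]$ is a gravity coalgebra.
\end{corollary}

Here Batalin-Vilkovisky and gravity coalgebras are as defined in \cite[\S2]{CG}.

\subsection{}
On the algebraic side, the structure of \cite{CG} was studied further by Abbaspour \cite{Ab}. Klamt \cite{Kl} lifted it to an action of a suspended cactus operad on the Hochschild chains of a commutative Frobenius algebra; see also Kaufmann \cite{Ka18}. These results take a strict Frobenius algebra as input, so they reach manifolds only through a model. For closed simply connected $M$ and real coefficients, Naef and Willwacher \cite{NW} identified the coproduct of the model with $\vee$. In that case Theorem \ref{main} recovers on homology the structure of \cite{CG}. In general $\vee$ is not a homotopy invariant of $M$, by Naef \cite{Na}.

On the geometric side, Goresky and Hingston \cite{GH} constructed their product and an associated Lie bracket on cohomology. Latschev and Oancea \cite{LO} obtained a Batalin-Vilkovisky bialgebra on reduced loop homology, over a field, for closed oriented smooth manifolds of dimension at least $4$. Individual operations on chains were constructed in \cite{HW} and \cite{DPR}. Homotopy coherent structures are known for the loop \emph{product}, see for example Irie \cite{Ir} and Clivio-Riegel \cite{CR}, and in Floer theory \cite{AGV}.

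Thus the statements about homology in the two corollaries are largely known for closed smooth manifolds. What is new is the coherent structure on chains. To our knowledge it had not been constructed on $C_*(LM,M)$ for general closed smooth $M$, even over $\Q$.

\begin{remark}
The chain-level statement gives operations which do not come from the Batalin-Vilkovisky operad. For $k=\mathbb F_p$, the top operation of Cohen \cite{Co} for $E_2$-algebras becomes an operation
$$H^i(LM,M;\mathbb F_p)\la H^{pi+(p-1)(m-2)}(LM,M;\mathbb F_p),$$
defined when $p=2$ or $i+m$ is even. On the other hand, the $E_2$-structure does not in general extend to an $E_3$-structure; see \S\ref{sharp}.
\end{remark}

\begin{remark}
Theorem \ref{main} concerns the operations of genus zero with one input in Sullivan's program \cite{Su07}. We do not treat higher genus, where the intersections below are no longer transverse. Nor do we prove chain-level compatibility with the loop product, or compare our structure at the chain level with the algebraic one of \cite{Kl}.
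\end{remark}

\subsection{}
The proof starts from the cactus correspondences of Voronov and Cohen-Jones \cite{CJ}, read in the direction which cuts a loop into lobes. As in \cite{Kl}, the lengths of the lobes account for the suspension. We do not choose Thom cocycles or retractions. Instead we form the operad of \emph{all} sheaf-theoretic operations supported on these correspondences. Over each cell of the space of cacti, the Thom class lies in the lowest degree in which there are any such operations, so there is no room for obstructions to coherence. Deligne's d\'ecalage \cite{De} turns this observation into a zigzag of operads. A related use of locality, for Poincar\'e duality in genus zero, appears in the work of Johnson-Freyd \cite{JF}.

Section 2 collects what we need about cacti, and Section 3 constructs the Thom classes. The operad of local operations is studied in Section 4. The coalgebra structure is obtained in Section 5. Section 6 identifies $\vee$ and $B$ and proves the corollaries. All signs follow the Koszul rule.

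\section{\bf Cacti and their cellular chains}

\subsection{}
A \emph{cactus} with $n$ lobes is a continuous map $c=(c_1,\dots,c_n):S^1\to(S^1)^n$ of the following form.
\begin{itemize}
\item The circle is a union of sets $I_1,\dots,I_n$ with disjoint interiors, each a nonempty finite union of closed arcs of positive length.
\item For $j\ne i$, the set $I_j$ lies in a single \emph{gap} of $I_i$, that is, in the closure of one component of $S^1\setminus I_i$.
\item The map $c_i$ moves forward with constant speed $1/|I_i|$ on $I_i$, and is constant on each gap of $I_i$.
\end{itemize}
Let $\cC(n)$ be the space of such maps, with the uniform topology. The compositions
$$c\circ_id=(c_1,\dots,c_{i-1},d_1c_i,\dots,d_rc_i,c_{i+1},\dots,c_n),\qquad c\in\cC(n),\ d\in\cC(r),$$
make $\cC$ an operad. It is Voronov's cactus operad with the total length normalized to $1$. It is connected to $\fD$ by a zigzag of operad maps which are weak equivalences in each arity; see \cite{Ka05} and \cite[\S4]{Sa}.

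Let $\cS(n)=\{x\in\R_{>0}^n:\sum x_i=1\}$. Replacing $x_i$ by $(x_iy_1,\dots,x_iy_r)$ makes $\cS$ an operad whose compositions are homeomorphisms; compare \cite{AK}. The lengths $|I_i|$ define a map of operads $\ell:\cC\to\cS$. It is continuous, because the Lipschitz constants $1/|I_i|$ are lower semicontinuous in $c$ and the lengths sum to $1$.

We denote by $J(c)$ the finite set of \emph{junctions} of $c$, that is, of boundary points of the sets $I_i$.

\begin{lemma}\label{junction}
\vi Two distinct points have the same image under $c$ if and only if they bound an arc which is a union of some of the $I_j$. Such points are junctions.

\vii Let $T$ be a neighborhood of $J(c)$. For $c'$ close to $c$ one has $J(c')\subset T$ and $I_i(c')\setminus T=I_i(c)\setminus T$ for all $i$.
\end{lemma}

\begin{proof}
Part \vi follows from $c_j(t)-c_j(s)=|[s,t]\cap I_j|/|I_j|$. For {\sf (ii)}, let $s$ be interior to $I_i(c)$, and choose short arcs in $I_i(c)$ on either side of $s$ and close to it. For $c'$ close to $c$, the map $c_i'$ is nonconstant on both arcs, so both meet $I_i(c')$. A gap of $I_i(c')$ between them would be too short to contain any $I_j(c')$, by continuity of $\ell$. Hence a fixed neighborhood of $s$ lies in $I_i(c')$. We conclude by compactness.
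\end{proof}

\subsection{}
We recall the usual cell structure. The \emph{cut points} of $c$ are $0$, the junctions, and for each $i$ the point at which $c_i$ leaves the value $0$. If there are $a+1$ of them, they divide $[0,1]$ into $a+1$ intervals. Record for each interval the set $I_i$ which contains it, and record for each $i$ the interval at whose start $c_i$ leaves $0$. There are finitely many possible records.

The cacti with a given record form an open $a$-simplex, parametrized by the lengths of the intervals. The parametrization extends continuously to those points of the closed simplex at which every $|I_i|$ is positive. It follows that $\ell$ is proper, and that these simplices together with $\infty$ form a finite CW structure on the one-point compactification $\cC(n)^+$. Rescaling the sets $I_i$ gives a homeomorphism
\begin{equation}\label{product}
\cC(n)\cong\cS(n)\times\cC_1(n),
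\end{equation}
where $\cC_1(n)$ is the compact fiber of $\ell$ over the barycenter. We write $\cC(n)^a\subset\cC(n)$ for the union of the cells of dimension at most $a$.

\begin{lemma}\label{cellular}
The compositions of $\cC$ are proper, and $\cC(n)^a\circ_i\cC(r)^b\subset\cC(n+r-1)^{a+b}$.
\end{lemma}

\begin{proof}
Properness holds because $\ell$ is proper and the compositions of $\cS$ are homeomorphisms. A cut point of $c\circ_id$ is a cut point of $c$ or lies in $I_i\cap c_i^{-1}(y)$ for a cut point $y$ of $d$. The latter set is one point or a pair of junctions of $c$, and for $y=0$ it consists of cut points of $c$. So $c\circ_id$ has at most $(a+1)+b$ cut points.
\end{proof}

Thus $\cC^+$ is an operad of pointed CW complexes with cellular compositions. Let $\cK$ be its DG operad of reduced cellular chains. In terms of Borel-Moore homology,
$$\cK(n)_a=H_a^{BM}\big(\cC(n)^a\setminus\cC(n)^{a-1}\big).$$

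\subsection{}
The next lemma is a form of d\'ecalage \cite{De}.

\begin{lemma}\label{decalage}
Let $\cO$ be a DG operad with finite filtrations $0=F_{-1}\cO(n)\subset F_0\cO(n)\subset\cdots$ by subcomplexes stable under the symmetric groups, such that $F_a\circ_iF_b\subset F_{a+b}$ and the unit lies in $F_0$. Let $\delta_n$ be integers with $\delta_{n+r-1}=\delta_n+\delta_r$, and assume
$$H_j(\gr_a\cO(n))=0\qquad\text{for }j>a-\delta_n.$$
Let $\cE$ be the DG operad with $\cE(n)_j=H_j(\gr_{j+\delta_n}\cO(n))$, whose differential is the connecting homomorphism. Then
$$\cO'(n)_j:=\{x\in F_{j+\delta_n}\cO(n)_j:\ \partial x\in F_{j+\delta_n-1}\}$$
is a DG suboperad of $\cO$, and the natural map $\cO'\to\cE$ is a quasi-isomorphism of operads.
\end{lemma}

\begin{proof}
The Leibniz rule shows that $\cO'$ is a suboperad, and $\cO'\to\cE$ is a surjective map of DG operads. Let $x$ be a cycle of degree $j$ in the kernel, and put $a=j+\delta_n$. Then $x=\partial y+z$ with $y\in F_a$ and $z\in F_{a-1}$ a cycle. The hypothesis gives $H_j(F_{a-1})=0$. Hence $x=\partial y'$ with $y'\in F_a$. The element $y'$ belongs to $\cO'(n)_{j+1}$ and maps to zero in $\cE$. So the kernel is acyclic.
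\end{proof}

Let $\Lambda_j$ be the coendomorphism operad of $k$ placed in degree $j$. Thus $\Lambda_j(n)$ has rank one and lies in degree $j(n-1)$. For the aritywise tensor product one has
$$\Lambda_j\ot\Lambda_{j'}\cong\Lambda_{j+j'},\qquad\CoEnd(V)\ot\Lambda_j\cong\CoEnd(V[-j]).$$

\begin{proposition}\label{model}
The DG operads $\cK$ and $\Lambda_1\ot C_*(\fD)$ are connected by a zigzag of quasi-isomorphisms.
\end{proposition}

\begin{proof}
Write $\overline C_*$ for reduced singular chains, with the shuffle product. Apply Lemma \ref{decalage}, with $\delta_n=0$, to the skeletal filtration of $\overline C_*(\cC^+)$. In this case the inclusion $\cO'\subset\cO$ induces the usual isomorphism between cellular and singular homology. Hence $\cK\simeq\overline C_*(\cC^+)$. In the same way $\overline C_*(\cS^+)$ is equivalent to its homology. The latter is $\Lambda_1$, by the homeomorphisms $\cS(n)\times\R_{>0}\cong\R_{>0}^n$.

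Let $\cU(n)=(\cS(n)\times\cC(n))\cup\{\infty\}$, where the basic neighborhoods of $\infty$ are the complements of the sets $K\times\cC(n)$ with $K$ compact. This is an operad of pointed spaces. The map $c\mapsto(\ell(c),c)$ and the shuffle product give maps of DG operads
$$\overline C_*(\cC^+)\la\overline C_*(\cU)\longleftarrow\overline C_*(\cS^+)\ot C_*(\cC).$$
By (\ref{product}), $\cC(n)$ deformation retracts onto $\cC_1(n)$, and $\cU(n)$ deformation retracts onto $(\cS(n)\times\cC_1(n))^+$. Under these retractions the first map is induced by the homeomorphism (\ref{product}), and the second is the K\"unneth map. So both are quasi-isomorphisms. Finally, $C_*(\cC)\simeq C_*(\fD)$.
\end{proof}

\section{\bf The Thom classes}

\subsection{}
Put $\delta_n=m(n-1)$ and
$$V_n=\Big\{(w_1,\dots,w_n)\in(\R^m)^n:\ \sum w_i=0\Big\}.$$
Summing the coordinates numbered $i,\dots,i+r-1$ gives an exact sequence
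\begin{equation}\label{ses}
0\la V_r\la V_{n+r-1}\la V_n\la0.
\end{equation}
For a real vector space $V$, let $o(V)=H^*(V,V\setminus0;k)$. This is a free module of rank one in homological degree $-\dim V$, and it is multiplicative in short exact sequences. By (\ref{ses}) the modules $o(V_n)$ form an operad. The isomorphisms $o(V_n)\ot o(\R^m)\cong o(\R^m)^{\ot n}$ identify this operad with $\Lambda_{-m}$.

For $c\in\cC(n)$ and a continuous $g:S^1\to\R^m$, let $f_i(c,g)$ be the sum of the increments $g(t)-g(s)$ over the arcs $[s,t]$ which make up $I_i$. Then
$$f(c,g)=(f_1(c,g),\dots,f_n(c,g))\in V_n.$$
The map $f$ is continuous, as one sees on each closed cell. Moreover,
\begin{equation}\label{factor}
g\text{ factors through }c\iff f(c,g)=0.
\end{equation}
Indeed, if $f(c,g)=0$, apply Lemma \ref{junction}{\sf (i)}. Conversely, if $g$ factors through $c$, then its increment along every gap of $I_i$ is zero, hence so is $f_i(c,g)$.

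A loop $\gamma\in LM$ factors through $c$ if and only if $f(c,\phi\gamma)=0$ for all continuous $\phi:M\to\R^m$. This is a closed condition on $(c,\gamma)$. When it holds, the \emph{lobes} $\gamma_i\in LM$ are defined by $\gamma=\gamma_ic_i$ on $I_i$.

The lobes depend continuously on $(c,\gamma)$. To see this, note that $c(I_i)$ is a coordinate circle $\iota_c:S^1\to(S^1)^n$ which varies continuously with $c$, and that $\gamma_i(t)=\gamma(s)$ whenever $c(s)=\iota_c(t)$. The relation $c(s)=\iota_c(t)$ is closed, and $s$ ranges over a compact space.

Finally, let $d\in\cC(r)$. The definitions give:
\begin{equation}\label{fcomp}
\begin{gathered}
f(c\circ_id,\phi\gamma)\text{ projects to }f(c,\phi\gamma)\text{ in (\ref{ses})};\\
f(c\circ_id,\phi\gamma)=f(d,\phi\gamma_i)\in V_r\quad\text{if $\gamma$ factors through $c$}.
\end{gathered}
\end{equation}

\subsection{}
A loop and its lobes need not determine the cactus. We repair this by adding a contractible factor to the loop space; it will be used in Lemma \ref{soft}.

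Let $\cL$ be the space of linear isometries $L^2(S^1)\to L^2(S^1)$, with the strong topology. It is metrizable, and composition is continuous. It is contractible by the usual argument: first compress $L^2[0,1]$ continuously onto $L^2[0,\frac12]$, and then rotate into a fixed isometry with image $L^2[\frac12,1]$. A cactus $c$ defines isometries
$$c_i^\sharp(\xi)=|I_i|^{-1/2}\,1_{I_i}\cdot(\xi\circ c_i).$$
They depend continuously on $c$, they determine $c$, and $(c\circ_id)^\sharp_{i+j-1}=c_i^\sharp d_j^\sharp$.

Put $X=(LM\setminus M)\times\cL$ and
$$Z_n=\{(c,\gamma,h)\in\cC(n)\times X:\ \gamma\text{ factors through $c$ and no lobe $\gamma_i$ is constant}\}.$$
This is a locally closed subset of $\cC(n)\times X$. We have continuous maps
$$X\xleftarrow{\ p\ }Z_n\xrightarrow{\ q\ }X^n,\qquad p(c,\gamma,h)=(\gamma,h),\qquad q_i(c,\gamma,h)=(\gamma_i,hc_i^\sharp).$$
For a locally closed $S\subset\cC(n)$, we write $Z_S=Z_n\cap(S\times X)$. Let $\Phi$ be the family of closed subsets of $X$ which lie in $K\times\cL$ for some closed $K\subset LM$ disjoint from $M$. It is a paracompactifying family of supports.

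\begin{lemma}\label{corr}
\vi The map $q$ is injective on each fiber of $p$.

\vii As a subspace of $\cC(n)\times\cC(r)\times X$, the fiber product $Z'=Z_n\times_XZ_r$, formed using $q_i$ and $p$, equals the preimage of $Z_{n+r-1}$ under $\circ_i\times\mathrm{id}$. The resulting map $\mu:Z'\to Z_{n+r-1}$ is proper and is compatible with the maps to $X$ and to $X^{n+r-1}$.

\viii If $P_1,\dots,P_n\in\Phi$, then $p$ is proper on $q^{-1}(P_1\times\dots\times P_n)$, and the image of this set belongs to $\Phi$.
\end{lemma}

\begin{proof}
\vi Since $h$ is injective, $h$ and the $hc_i^\sharp$ determine $c$.

\vii By (\ref{fcomp}), $\gamma$ factors through $c\circ_id$ if and only if it factors through $c$ and $\gamma_i$ factors through $d$. Its lobes are then the $\gamma_j$ with $j\ne i$, together with the lobes of $\gamma_i$. If the latter are nonconstant, so is $\gamma_i$. Properness follows from Lemma \ref{cellular}.

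\viii Let $K_1,\dots,K_n$ be closed in $LM$ and disjoint from $M$. Let $Q$ be the set of $(c,\gamma)\in\cC(n)\times LM$ such that $\gamma$ factors through $c$ and $\gamma_i\in K_i$ for all $i$. It is closed, and its projection to $LM$ misses $M$. It suffices to show that $Q\to LM$ is proper.

Let $(c^\nu,\gamma^\nu)$ be a sequence in $Q$ with $\gamma^\nu$ convergent. Suppose that $|I_i(c^\nu)|\to0$ along a subsequence. The set $I_i(c^\nu)$ has at most $n$ components, and its image under $\gamma^\nu$ is the connected image of $\gamma_i^\nu$. By equicontinuity, a subsequence of the $\gamma_i^\nu$ converges to a constant loop. This is impossible, since $\gamma_i^\nu\in K_i$. So $\ell(c^\nu)$ stays in a compact set, and $c^\nu$ has a convergent subsequence.
\end{proof}

\subsection{}
A \emph{chart} at $z=(c,\gamma,h)\in Z_n$ is a continuous map $\phi:M\to\R^m$ which restricts to an orientation-preserving open embedding on an open neighborhood $U$ of the finite set $\gamma(J(c))$. In characteristic $2$ we drop the condition on orientations. Charts exist by the Tietze theorem. By Lemma \ref{junction}{\sf (ii)}, a chart at $z$ is also a chart at all nearby points of $Z_n$. Define
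$$f_\phi:\cC(n)\times X\la V_n,\qquad(c',\gamma',h')\longmapsto f(c',\phi\gamma').$$

\begin{lemma}\label{flat}
Near $z$ one has $Z_n=f_\phi^{-1}(0)$. There is a homeomorphism over $\cC(n)$ from a neighborhood of $z$ in $\cC(n)\times X$ onto a neighborhood of $(z,0)$ in $Z_n\times V_n$, which is the identity on $Z_n$ and whose second component is $f_\phi$.
\end{lemma}

\begin{proof}
Choose a compact neighborhood $T$ of $J(c)$ with $\gamma(T)\subset U$. For $(c',\gamma')$ near $(c,\gamma)$, the map $\phi$ is injective on $\gamma'(J(c'))$. By Lemma \ref{junction}{\sf (i)}, $\gamma'$ factors through $c'$ if and only if $\phi\gamma'$ does. The first assertion now follows from (\ref{factor}) and the continuity of the lobes.

The linear map $g\mapsto f(c,g)$ depends only on $g|_{J(c)}$. It is onto $V_n$: given $w$, take $g$ with derivative $w_i/|I_i|$ on $I_i$. So we can choose maps $\beta_w:S^1\to\R^m$, linear in $w\in V_n$, which are supported in the interior of $T$, are constant near each junction, and satisfy $f(c,\beta_w)=w$. By Lemma \ref{junction}{\sf (ii)}, $f(c',\beta_w)=w$ for all $c'$ near $c$.

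For $\gamma'$ near $\gamma$ and $w$ small, let $\gamma'+w$ be the loop equal to $(\phi|_U)^{-1}(\phi\gamma'+\beta_w)$ on $T$ and to $\gamma'$ elsewhere. This is a local action of $V_n$, and
$$f_\phi(c',\gamma'+w,h')=f_\phi(c',\gamma',h')+w.$$
The required homeomorphism sends $(c',\gamma',h')$ to $((c',\gamma'-w,h'),w)$, where $w=f_\phi(c',\gamma',h')$.
\end{proof}

For a sheaf $\cG$ and a locally closed set $Z$, we write $\cG_Z$ for the restriction of $\cG$ to $Z$, extended by zero. The cohomology of a space with supports in $Z$ is $H^j_Z=\Ext^j(k_Z,k)$.

The homeomorphism of Lemma \ref{flat} lies over $\cC(n)$, so it can be pulled back along any map to $\cC(n)$. By homotopy invariance of sheaf cohomology, the local cohomology sheaves of $S\times X$ along $Z_S$ are therefore concentrated in degree $\delta_n$, where they are locally constant of rank one. In particular,
\begin{equation}\label{purity}
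H^j_{Z_S}(S\times X)=0\qquad\text{for }j<\delta_n,
\end{equation}
and classes of degree $\delta_n$ are the same as sections of this locally constant sheaf. The same holds for $Z'\subset\cC(n)\times\cC(r)\times X$, in degree $\delta_{n+r-1}$.

\begin{proposition}\label{thom}
There are unique maps
$$\theta_n:o(V_n)\la\Ext^{\delta_n}_{\cC(n)\times X}(k_{Z_n},k)$$
such that the germ of $\theta_n(v)$ at $z$ is $f_\phi^*v$ for every chart $\phi$ at $z$. They are equivariant under permutations. On $\cC(n)\times\cC(r)\times X$ they satisfy
\begin{equation}\label{mult}
(\circ_i\times\mathrm{id})^*\theta_{n+r-1}(v\circ_iv')=\theta_n(v)\cdot q_i^*\theta_r(v'),
\end{equation}
where the right side is the composite $k_{Z'}\to k_{\cC(r)\times Z_n}\to k$ of classes of degrees $\delta_r$ and $\delta_n$.
\end{proposition}

\begin{proof}
We first show that the germ of $f_\phi^*v$ at $z=(c,\gamma,h)$ does not depend on $\phi$. By Lemma \ref{flat}, it is determined by its restriction to $\{c\}\times X$. On this slice $f_\phi$ is the composite
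$$X\la M^{J(c)}\xrightarrow{\ \phi\ }(\R^m)^{J(c)}\la V_n.$$
The first map is evaluation. The last map is a linear surjection whose kernel, by (\ref{factor}), is the partial diagonal $(\R^m)^{c(J(c))}$. A change of chart preserves the orientation of $(\R^m)^{J(c)}$ and that of the partial diagonal. It therefore preserves the coorientation of the partial diagonal, and hence the germ. In characteristic $2$ the coorientation plays no role. So the germs glue to $\theta_n(v)$, and equivariance is clear.

Equation (\ref{mult}) can be checked on germs at a point $(c,d,\gamma,h)$ of $Z'$. Choose a chart $\phi$ for $(c\circ_id,\gamma)$. The set $\gamma(J(c\circ_id))$ contains $\gamma(J(c))$ and $\gamma_i(J(d))$, so $\phi$ is also a chart for $(c,\gamma)$ and for $(d,\gamma_i)$. Consider the map $f(c\circ_id,\phi\gamma)$ to $V_{n+r-1}$. By (\ref{fcomp}), near our point it pulls back the flag $0\subset V_r\subset V_{n+r-1}$ to
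$$Z'\subset\cC(r)\times Z_n\subset\cC(n)\times\cC(r)\times X.$$
Again by (\ref{fcomp}), it pulls back $v\circ_iv'$, $v$ and $v'$ to the three classes in (\ref{mult}). Thus (\ref{mult}) is the pullback of the identity which defines $v\circ_iv'$.
\end{proof}

\section{\bf The operad of local operations}

\subsection{}
Since $X$ is not locally compact, we use the following results of Schn\"urer and Soergel \cite{SS}. They are stated there for abelian sheaves, and the proofs are the same for sheaves of $k$-modules.

Let $g$ be a separated locally proper map. Examples are locally closed embeddings, separated proper maps, projections with locally compact Hausdorff fiber, and composites of these, such as $p$. Then the proper direct image $g_!$ is compatible with composition and base change, and satisfies the projection formula for flat sheaves. A sheaf is \emph{$g$-c-soft} if its restriction to every fiber of $g$ is c-soft, and such a sheaf is $g_!$-acyclic. The derived functor $Rg_!$ is also compatible with composition and base change and satisfies the projection formula. If $g_!$ has finite cohomological dimension, then $Rg_!$ has a right adjoint $g^!$.

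In particular, for the projection $\pi:\R^a\times X\to X$ one has
\begin{equation}\label{verdier}
\Ext^j_X(R\pi_!\cG,k)\cong\Ext^{j+a}_{\R^a\times X}(\cG,k).
\end{equation}
Indeed, let $U$ be an open ball and let $U'\subset X$ be open. Base change gives $H^{j-a}(U\times U',\pi^!k)=H^j(U',k)=H^j(U\times U',k)$. So the trace map identifies $\pi^!k$ with $k$ placed in cohomological degree $-a$.

Over $k$, flat means torsion-free. We need a resolution which is flat and also computes $\Ext$. If $k$ is a field, the Godement resolution will do.

\begin{lemma}\label{resolution}
There is a resolution $k_X\to\cR^0\to\cR^1\to\cdots$ by torsion-free sheaves, each a product $\prod_{x\in X}(i_x)_*N_x$ of skyscraper sheaves, with the following properties. The functor $\Hom(-,\cR)$ takes short exact sequences of complexes of torsion-free sheaves to short exact sequences. For every complex $T$ of torsion-free sheaves, $H^j\Hom(T,\cR)=\Ext^j(T,k)$.
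\end{lemma}

\begin{proof}
For a $k$-module $N$ put $N^+=\Hom_\Z(N,\Q/\Z)$. The functor $N\mapsto N^{++}$ is exact, and $N$ embeds in $N^{++}$. For a torsion-free sheaf $\cG$, consider the embedding
$$\cG\la\cG':=\prod_x(i_x)_*(\cG_x^{++}).$$
The sheaf $\cG'$ is torsion-free. For $t\in k$, the composite
$$\cG_x/t\la\cG'_x/t\la\cG_x^{++}/t=(\cG_x/t)^{++}$$
is injective. Hence $\cG'/\cG$ is torsion-free. Starting from $k_X$ and iterating, we obtain $\cR$.

For a sheaf $T$ we have $\Hom(T,\cG')=\prod_x(T_x\ot_k\cG_x^+)^+$. This is exact on short exact sequences of flat sheaves, which gives the first property.

Let $T$ be an acyclic complex of torsion-free sheaves. Its sheaves of cycles are torsion-free, so each $\Hom(T,\cR^j)$ is acyclic. Then $\Hom(T,\cR)$ is acyclic, being the limit of a tower of acyclic complexes with surjective transition maps. So $\Hom(-,\cR)$ preserves quasi-isomorphisms between complexes of torsion-free sheaves. Every complex of sheaves receives a quasi-isomorphism from such a complex, and the second property follows.
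\end{proof}

Put
$$\cT_n=q_1^{-1}\cR\ot\dots\ot q_n^{-1}\cR.$$
This is a resolution of the constant sheaf on $Z_n$ by torsion-free sheaves.

\begin{lemma}\label{soft}
The terms of $\cT_n$ are $p$-c-soft.
\end{lemma}

\begin{proof}
Every function $X\to k$, continuous or not, acts on $\cR^j$. Hence, if $P\subset X^n$ is a finite union of open boxes, its characteristic function defines an endomorphism $1_P$ of $\cR^{j_1}\boxtimes\dots\boxtimes\cR^{j_n}$. It is the identity on $P$ and zero outside the closure of $P$.

A fiber of $p$ is locally compact. Let $s$ be a section over a compact subset $K$ of the fiber, and extend $s$ to a compact neighborhood $K'$ of $K$ in the fiber. By Lemma \ref{corr}{\sf (i)}, the compact sets $q(K)$ and $q(\partial K')$ are disjoint. Choose $P\supset q(K)$ with closure disjoint from $q(\partial K')$. Then $1_Ps$ agrees with $s$ on $K$ and vanishes near $\partial K'$, so it extends by zero to the fiber.
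\end{proof}

For a locally closed $S\subset\cC(n)$, put $T_S=p_!((\cT_n)_{Z_S})$. Restriction to a locally closed set and extension by zero preserve c-softness \cite[\S2.5]{KS}. So $T_S$ is a complex of torsion-free sheaves which represents $Rp_!k_{Z_S}$. For $S'$ closed in $S$ we have an exact sequence
\begin{equation}\label{Tses}
0\la T_{S\setminus S'}\la T_S\la T_{S'}\la0.
\end{equation}

\subsection{}
Define the complex of \emph{local operations} and its filtration by
$$\cO(n)=\Hom(p_!\cT_n,\cR),\qquad F_a\cO(n)=\Hom(T_{\cC(n)^a},\cR).$$
In the notation of Lemma \ref{corr}{\sf (ii)}, let $p'=p\mu:Z'\to X$. For $\alpha\in\cO(n)$ and $\beta\in\cO(r)$, let $\alpha\circ_i\beta$ be the composite
\begin{multline}\label{compose}
p_!\cT_{n+r-1}\la p'_!\mu^{-1}\cT_{n+r-1}
\cong p_!\big(q_1^{-1}\cR\ot\dots\ot q_i^{-1}p_!\cT_r\ot\dots\ot q_n^{-1}\cR\big)\\
\xrightarrow{\ \beta\ }p_!\cT_n\xrightarrow{\ \alpha\ }\cR.
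\end{multline}
The first arrow is pullback along the proper map $\mu$. The isomorphism comes from base change and the projection formula.

\begin{lemma}\label{operad}
These compositions make $\cO$ a filtered DG operad which satisfies the hypotheses of Lemma \ref{decalage} with $\delta_n=m(n-1)$.
\end{lemma}

\begin{proof}
Equivariance is clear. The unit is the identity of $\cR=T_{\{\mathrm{id}\}}$, where $\mathrm{id}$ is the $0$-cell of $\cC(1)$.

Associativity can be checked on stalks, where $p_!$ means compactly supported sections over a fiber. Both bracketings of a triple composite first pull a section back to the triple fiber product. They do so along the same map, since $\cC$ is an operad. They then apply the three operations, each in its own fiber variable. If the two inner operations are inserted in different inputs of the outer one, they act on different tensor factors, and so they commute up to the Koszul sign.

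If $\alpha\in F_a$ and $\beta\in F_b$, then (\ref{compose}) depends only on the restriction of a section to the part of $Z'$ over $\cC(n)^a\times\cC(r)^b$. By Lemma \ref{cellular}, $\alpha\circ_i\beta\in F_{a+b}$.

By (\ref{Tses}) and Lemma \ref{resolution}, $\gr_a\cO(n)$ is the sum of the complexes $\Hom(T_e,\cR)$ over the open $a$-cells $e$. By (\ref{verdier}),
$$H_j\Hom(T_e,\cR)=\Ext^{-j}(Rp_!k_{Z_e},k)\cong H^{a-j}_{Z_e}(e\times X).$$
This vanishes for $j>a-\delta_n$, by (\ref{purity}).
\end{proof}

We thus obtain from Lemma \ref{decalage} operads $\cO'\subset\cO$ and $\cE$, and a quasi-isomorphism $\cO'\to\cE$.

\subsection{}
Let $S\subset\cC(n)$ be locally closed, and let $\pi:\cC(n)\times X\to X$ be the projection. A class
$$\xi\in H^{BM}_a(S)=\Ext^{-a}(R\Gamma_c(S,k),k)$$
defines a morphism $\int_\xi$ of homological degree $a$ from the constant complex $R\pi_!k_{S\times X}$ to $k_X$. For $v\in o(V_n)$, define $\Theta_S(\xi\ot v)\in\Ext^{\delta_n-a}(Rp_!k_{Z_S},k)$ to be the composite
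$$Rp_!k_{Z_S}=R\pi_!k_{Z_S}\xrightarrow{\ \theta_n(v)\ }R\pi_!k_{S\times X}\xrightarrow{\ \int_\xi\ }k_X.$$
Taking for $S$ the union $S_a$ of the open $a$-cells, we get maps
$$\Theta:\cK(n)_a\ot o(V_n)\la\cE(n)_{a-\delta_n}.$$

\begin{proposition}\label{Theta}
The maps $\Theta$ form a morphism of DG operads $\cK\ot\Lambda_{-m}\to\cE$.
\end{proposition}

\begin{proof}
They are equivariant and preserve the unit. The differentials of $\cK$ and $\cE$ are the connecting homomorphisms attached to the closed subset $S_{a-1}$ of $S_a\cup S_{a-1}$. Tensoring the single morphism $\theta_n(v)$ with the exact sequence
$$0\la k_{S_a\times X}\la k_{(S_a\cup S_{a-1})\times X}\la k_{S_{a-1}\times X}\la0$$
gives a morphism of distinguished triangles. Hence $\Theta$ is a chain map.

Now let $S\subset\cC(n)$, $S'\subset\cC(r)$ and $S''\subset\cC(n+r-1)$ be the unions of the open cells of dimensions $a$, $b$ and $a+b$. Let $O$ be the preimage of $S''$ in $\cC(n)^a\times\cC(r)^b$. By Lemma \ref{cellular}, $O$ is open in $S\times S'$ and proper over $S''$. The composition in $\cK$ is dual to the map
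\begin{equation}\label{cellcomp}
R\Gamma_c(S'')\la R\Gamma_c(O)\la R\Gamma_c(S\times S')
\end{equation}
given by pullback followed by extension by zero.

By (\ref{compose}), the composition in $\gr\cO$ begins with the analogous map
\begin{equation}\label{sheafcomp}
Rp_!k_{Z_{S''}}\la Rp'_!k_{Z'_O}\la Rp'_!k_{Z'_{S\times S'}},
\end{equation}
where the subscripts indicate the parts of $Z'$ over $O$ and over $S\times S'$. It then applies the two operations in turn. Here we may pass to derived functors, because the transformation $p_!\to Rp_!$ is natural and is a quasi-isomorphism on the complexes which define $T_S$, $T_{S'}$ and $T_{S''}$.

Take the two operations to be $\Theta(\xi\ot v)$ and $\Theta(\xi'\ot v')$. By base change, what follows (\ref{sheafcomp}) is $q_i^*\theta_r(v')$, then $\int_{\xi'}$, then $\theta_n(v)$, then $\int_\xi$. The class $\theta_n(v)$ is pulled back along the projection which forgets $\cC(r)$. It therefore commutes with $\int_{\xi'}$ up to the Koszul sign. By (\ref{mult}), the four steps amount to
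$$(-1)^{b\delta_n}\int_{\xi\times\xi'}\circ\ (\circ_i\times\mathrm{id})^*\theta_{n+r-1}(v\circ_iv').$$
Since the Thom class is now a pullback from $\cC(n+r-1)\times X$, it can be applied before (\ref{sheafcomp}), which then becomes (\ref{cellcomp}). The result is
$$(-1)^{b\delta_n}\,\Theta\big((\xi\circ_i\xi')\ot(v\circ_iv')\big)=\Theta\big((\xi\ot v)\circ_i(\xi'\ot v')\big).\qedhere$$
\end{proof}

\section{\bf The framed $E_2$-coalgebra}

\subsection{}
The operad $\cO$ acts on cochains. To obtain a coalgebra structure on chains, without any finiteness assumption, we let it act on cochains with arbitrary coefficients.

For a free $k$-module $N$, put
$$A(N)=\Gamma_\Phi(X,\cR\ot N).$$
Let $\mathcal N$ be a small full DG category of bounded below complexes of free $k$-modules which contains $\tC$ and is closed under shifts, cones and tensor products. Extend $A$ to a DG functor on $\mathcal N$ by taking product total complexes.

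For DG functors $G,G'$ from $\mathcal N$ to complexes, let $[G,G'](n)$ be the complex of natural transformations
$$G(N_1)\ot\dots\ot G(N_n)\la G'(N_1\ot\dots\ot N_n).$$
Then $\End(G):=[G,G]$ is a DG operad. For $P\in\mathcal N$ write $h^P=\Hom(P,-)$. The Yoneda lemma gives $\End(h^{\tC})=\CoEnd(\tC)$.

\begin{lemma}\label{action}
There is a morphism of DG operads $\cO\to\End(A)$.
\end{lemma}

\begin{proof}
Let $N_1,\dots,N_n$ be free modules with tensor product $N$, and let $s_i\in A(N_i)$. By Lemma \ref{corr}{\sf (iii)} and the projection formula, $q_1^{-1}s_1\ot\dots\ot q_n^{-1}s_n$ is an element of
$$\Gamma_\Phi(X,p_!(\cT_n\ot N))=\Gamma_\Phi(X,p_!\cT_n\ot N).$$
Applying $\alpha\in\cO(n)$ gives an element $\alpha(s_1,\dots,s_n)$ of $A(N)$, natural in the $N_i$. The first two steps of (\ref{compose}) take a product section to the corresponding iterated product section, so this action respects compositions. It extends to bounded below complexes, since each term of their tensor product is a finite sum.
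\end{proof}

\begin{lemma}\label{represent}
There is a cycle $u\in A(\tC)$ such that the associated transformation $h^{\tC}\to A$ is a quasi-isomorphism on every object of $\mathcal N$.
\end{lemma}

\begin{proof}
First let $N$ be a free module. Let $\mathcal A_N$ be the complex of sheaves of $N$-valued singular cochains on $LM\setminus M$, and let $\mathrm{pr}:X\to LM\setminus M$ be the projection. Let $\Phi_0$ be the family of closed subsets of $LM$ disjoint from $M$, and let $U$ range over the open neighborhoods of $M$ in $LM$. We have maps, natural in $N$,
\begin{multline*}
\Hom(\tC,N)\longleftarrow\varinjlim_UC^*(LM,U;N)\la\Gamma_{\Phi_0}(LM\setminus M,\mathcal A_N)\\
\la\Gamma_\Phi(X,\cR\ot\mathrm{pr}^{-1}\mathcal A_N)\longleftarrow A(N).
\end{multline*}
The spaces $M$ and $LM$ are metrizable ANRs, hence locally contractible. So the first two maps are quasi-isomorphisms, by tautness and the comparison of singular and sheaf cohomology \cite[\S II.10, \S III.1]{Br}.

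The complexes $\cR\ot N$ and $\cR\ot\mathrm{pr}^{-1}\mathcal A_N$ resolve the constant sheaf $N$. Their terms are modules over the flabby sheaf of all functions $X\to k$, so they are $\Phi$-soft. Hence the fourth map is a quasi-isomorphism. On cohomology the third map is the colimit over $K\in\Phi_0$ of the maps
$$H^*_K(LM\setminus M;N)\la H^*_{K\times\cL}(X;N).$$
These are isomorphisms because $\cL$ is contractible.

Over a principal ideal domain, a complex of free modules is the product of two-term complexes in degrees $j$ and $j+1$, one for each $j$. So the four maps remain quasi-isomorphisms on $\mathcal N$ after product totalization. Let $u$ represent the class corresponding to the identity of $\tC$. By naturality, $u$ induces on homology the isomorphism just constructed.
\end{proof}

\subsection{}
We transfer the action from $A$ to $h^{\tC}$ by means of the endomorphism operad of a map, as in \cite{BM}.

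\begin{lemma}\label{transfer}
There is a morphism $\End(A)\to\CoEnd(\tC)$ in the homotopy category of DG operads. On homology it sends $\alpha$ to the class corresponding to $\alpha(u,\dots,u)$ under $H\Hom(\tC,\tC^{\ot n})\cong HA(\tC^{\ot n})$.
\end{lemma}

\begin{proof}
Every homogeneous element of $A(N)$ lies in the image of a transformation $h^D\to A$ with $D$ contractible: take for $D$ a shift of the cone of $\mathrm{id}_N$. Let $G$ be the direct sum of $h^{\tC}$ and of all these functors $h^D$. By Lemma \ref{represent} we get a surjective quasi-isomorphism $\rho_1:G\to A$. The projection $\rho_2:G\to h^{\tC}$ is another one.

Write $G=\bigoplus_\lambda h^{P_\lambda}$. By the Yoneda lemma,
$$[G,G'](n)=\prod_{\lambda_1,\dots,\lambda_n}G'(P_{\lambda_1}\ot\dots\ot P_{\lambda_n}).$$
So $[G,-]$ preserves surjective quasi-isomorphisms. For such a map $\rho:G\to G'$, let
$$\End(\rho)=\End(G)\times_{[G,G']}\End(G')$$
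be the operad of pairs of operations intertwined by $\rho$. The projection $\End(\rho)\to\End(G')$ is a pullback of a surjective quasi-isomorphism, hence a quasi-isomorphism.

For $\rho_2$, the map $\End(h^{\tC})\to[G,h^{\tC}]$ is also a quasi-isomorphism, because the remaining factors of the product are acyclic. Hence $\End(\rho_2)\to\End(G)$ is a quasi-isomorphism. The required zigzag is
$$\End(A)\xleftarrow{\ \sim\ }\End(\rho_1)\la\End(G)\xleftarrow{\ \sim\ }\End(\rho_2)\xrightarrow{\ \sim\ }\CoEnd(\tC).$$
Its effect on homology is seen by evaluating on $\mathrm{id}_{\tC}\in G(\tC)$.
\end{proof}

\subsection{}
Propositions \ref{model} and \ref{Theta} and Lemmas \ref{decalage}, \ref{operad}, \ref{action} and \ref{transfer} give a morphism
$$\Lambda_{1-m}\ot C_*(\fD)\simeq\cK\ot\Lambda_{-m}\xrightarrow{\ \Theta\ }\cE\xleftarrow{\ \sim\ }\cO'\subset\cO\la\End(A)\la\CoEnd(\tC)$$
in the homotopy category of DG operads. Tensoring with $\Lambda_{m-1}$, we obtain
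$$C_*(\fD)\la\CoEnd(\tC[1-m]).$$
This proves the first assertion of Theorem \ref{main}.

\section{\bf The Batalin-Vilkovisky coalgebra and the gravity coalgebra}

\subsection{}
The following lemma completes the proof of Theorem \ref{main}.

\begin{lemma}
The generators of $H_0(\fD(2))$ and $H_1(\fD(1))$ act by $\pm\vee$ and $\pm B$, up to chain homotopy.
\end{lemma}

\begin{proof}
Let $e\cong(0,1)$ be the cell of $\cC(2)$ consisting of the cacti with $I_1=[0,s]$, $I_2=[s,1]$ and $c(0)=(0,0)$. It is closed in $\cC(2)$, so $[e]$ is a cycle of $\cK(2)$. The map $\ell$ takes $e$ homeomorphically onto $\cS(2)$, and $\cC(2)$ is connected. Hence $[e]$ corresponds under Proposition \ref{model} to a generator of $H_0(\fD(2))$.

Let $v\in o(V_2)$ be a generator coming from an orientation. The class $\Theta_e([e]\ot v)$ is represented by a cycle in $\Hom(T_e,\cR)\subset F_1\cO(2)$. This cycle belongs to $\cO'(2)$ and lifts $\Theta([e]\ot v)$. On cohomology it acts by pulling back along $q$, applying $\theta_2(v)$, and integrating over $e$. All three steps are compatible with forgetting the contractible factor $\cL$, which we now do.

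Put $W=e\times(LM\setminus M)=([0,1]\times LM)\setminus\cF_0$. Then $Z_e$ is the open subset of $\cF$ which $\cut$ maps to pairs of nonconstant loops, and $q=\cut$ on $Z_e$. Over $e$ we have
$$f_\phi=(w,-w),\qquad w=\phi\gamma(s)-\phi\gamma(0).$$
So $\theta_2(v)$ is, up to sign, the restriction of $\tau\in\Ext^m(k_\cF,k)$ to $Z_e$. In other words, the morphism $k_{Z_e}\to k_W$ of degree $m$ given by $\theta_2(v)$ is the inclusion $k_{Z_e}\to k_{\cF\cap W}$ followed by $\pm\tau$.

Taking cohomology over $[0,1]\times LM$, we recover the first two arrows of (\ref{GH}). Integration over $e$ is the final isomorphism in (\ref{GH}). This holds with arbitrary coefficients, so by Lemma \ref{transfer} the chain map attached to $[e]$ is homotopic to $\pm\vee$.

For $n=1$ we have $\cC(1)=S^1$ and $Z_1=S^1\times X$. The Thom class is $1$, and $q$ rotates the loop. So the fundamental class of $\cC(1)$ acts by pullback along the rotation action followed by integration over $S^1$. This is dual to $\pm B$.
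\end{proof}

\subsection{}
Corollary \ref{corBV} follows from Theorem \ref{main}. For cochains, compose with the map of operads $\CoEnd(V)\to\End(\Hom(V,k))$. For homology over a field, use the K\"unneth isomorphism and Getzler's identification of $H_*(\fD)$ with the Batalin-Vilkovisky operad \cite{Ge}.

For Corollary \ref{corgrav}, the Gysin sequence provides maps
$$\mathsf e:H_*(LM,M)\to H^{S^1}_*(LM,M),\qquad\mathsf m:H^{S^1}_*(LM,M)\to H_{*+1}(LM,M)$$
with $\mathsf e\mathsf m=0$ and $\mathsf m\mathsf e=B$. By \cite[\S6]{CG}, given such maps and a Batalin-Vilkovisky coalgebra with iterated coproducts $\vee_n$, the operators $\mathsf e^{\ot n}\circ\vee_n\circ\mathsf m$ define a gravity coalgebra.

\subsection{}\label{sharp}
Finally, we show that $E_2$ cannot be replaced by $E_3$. Take $M=\R/\Z$ and $k=\mathbb F_2$. For $j\neq0$, let $a_j\in H_0(LM,M)$ be the class of the loop $t\mapsto jt$, and let $b_j\in H_1(LM,M)$ be the class of its family of translates. Then $Ba_j=jb_j$.

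The loop $t\mapsto2t$ returns to its base point at exactly one time in $(0,1)$, and does so transversally. Hence $\vee a_2=a_1\ot a_1$. The generator of the first homology of the little $2$-disks operad in arity two acts by the cobracket, whose value on $a_2$ is
$$\vee Ba_2+(B\ot1+1\ot B)\vee a_2=b_1\ot a_1+a_1\ot b_1\ne0.$$
In an $E_3$-coalgebra this operation vanishes, since the space of binary operations has the homotopy type of $S^2$.

\end{document}
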